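\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lu}{Lu}

\title{Boolean Ramsey numbers are almost quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R_k(Q_n)$ be the least $N$ such that every $k$-coloring of the Boolean
lattice $Q_N$ contains a monochromatic induced copy of $Q_n$. For two colors the
best known bounds were $\widetilde\Omega(n^{3/2})$ and $O(n^2)$. We prove that
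\[
 c\,\frac{kn^2}{\ln^3(kn)}\le R_k(Q_n)\le Ckn^2\qquad(k\ge2,\ n\ge1)
\]
with absolute constants $c,C>0$. In particular $R_2(Q_n)=n^{2-o(1)}$, which
solves a problem of Gajdzica, Hodor and Micek. The upper bound follows from a
density theorem: a family with no induced copy of a poset of height $h$ and
$2$-dimension $d$ has Lubell mass $O(hd)$. This replaces the exponential
constants in the theorems of Methuku and P\'alv\"olgyi and of M\'eroueh by a
polynomial one, and for Boolean lattices it is sharp up to one logarithm.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q_N=(2^{[N]},\subseteq)$. A family $\cF\subseteq2^{[N]}$ contains an
\emph{induced copy} of a finite poset $P$ if there is a map $\phi\colon P\to\cF$
such that $u\le v$ if and only if $\phi(u)\subseteq\phi(v)$. Otherwise $\cF$ is
\emph{$P$-free}. The Ramsey number $R_k(P)$ is the least $N$ such that $2^{[N]}$
cannot be partitioned into $k$ families that are all $P$-free. We write
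$R(n)=R_2(Q_n)$.

\subsection{Ramsey numbers}
Axenovich and Walzer~\cite{AW} introduced these numbers and proved
$2n\le R(n)\le n^2+2n$; the idea behind the upper bound goes back to Kierstead and
Trotter~\cite{KT}. The upper bound was improved to $n^2-n+2$ by Lu and
Thompson~\cite{LT}, and to $n^2-(1-o(1))n\log_2n$ by Axenovich and
Winter~\cite{AWi}. The lower bound was raised to $2n+1$ by Cox and
Stolee~\cite{CS} and Bohman and Peng~\cite{BP}, to $2.02n$ by Winter~\cite{Wi},
and to $2.7n+O(1)$ by Ivan and Wessels~\cite{IW}. Very recently Gajdzica, Hodor and
Micek~\cite{GHM} obtained the first superlinear bound,
\[
 R(n)=\Omega\bigl((n/\ln n)^{3/2}\bigr).
\]
They asked for the infimum $\alpha^*\in[3/2,2]$ of all $\alpha$ with
$R(n)=O(n^\alpha)$. We show that $\alpha^*=2$.

\begin{theorem}\label{thm:two}
For all sufficiently large $n$,
\[
 R(n)>\frac{n^2}{4000\ln^3n}.
\]
\end{theorem}

For more colors, iterating the argument of~\cite{AW} gives $R_k(Q_n)=O_k(n^k)$.
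Axenovich and Walzer also proved that $R_k(Q_n)$ is linear in $k$ for fixed $n$,
with a constant that comes from M\'eroueh's theorem below. We show that the
exponent of $n$ does not depend on the number of colors, and determine
$R_k(Q_n)$ up to a polylogarithmic factor for all values of both parameters.

\begin{theorem}\label{thm:many}
There is an absolute constant $c>0$ such that for all $k\ge2$ and $n\ge1$,
\[
 c\,\frac{kn^2}{\ln^3(kn)}\le R_k(Q_n)\le107\,kn^2 .
\]
\end{theorem}

We do not determine the power of the logarithm. In particular, the conjecture of
Lu and Thompson~\cite{LT} that $R(n)=o(n^2)$ remains open.
Theorem~\ref{thm:two} shows that the saving over $n^2$ is at most a factor
$O(\ln^3n)$.

\subsection{Forbidden induced subposets}
The \emph{Lubell mass} of $\cF\subseteq2^{[N]}$ is
$\Lu(\cF)=\sum_{F\in\cF}\binom N{|F|}^{-1}$. Put
\[
 \kappa(P)=\sup\frac{|\cF|}{\binom N{\lfloor N/2\rfloor}},\qquad
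 \lambda(P)=\sup\Lu(\cF),
\]
where both suprema are over all $N$ and all $P$-free $\cF\subseteq2^{[N]}$.
Clearly $\kappa(P)\le\lambda(P)$. Methuku and P\'alv\"olgyi~\cite{MP} proved that
$\kappa(P)$ is finite, and M\'eroueh~\cite{Me} proved that $\lambda(P)$ is finite.
Their constants are in general at least exponential in $|P|$; see~\cite{To}.
The \emph{height} of $P$ is the size of its largest chain. Lu and
Milans~\cite{LM} obtained a constant $O(|P|)$ for posets of height two. For posets
of height $h$ and large $N$, Tomon~\cite{To} proved
$|\cF|\le|P|^{c_h}\binom N{\lfloor N/2\rfloor}$ with $c_h=2^{O(h\log h)}$.

\begin{theorem}\label{thm:lubell}
\textup{(a)} If $P$ has height $h\ge1$ and $Q_d$ contains an induced copy of $P$,
where $d\ge1$, then
\[
 \lambda(P)\le81d(h-1)+26d .
\]
\textup{(b)} As $n\to\infty$, we have $\kappa(Q_n)=\Omega(n^2/\ln n)$.
\end{theorem}

The least $d$ such that $Q_d$ contains an induced copy of $P$ is the
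\emph{$2$-dimension} of $P$. It is at most $|P|$, as the map
$u\mapsto\{v:v\le u\}$ shows. Hence $\lambda(P)\le81h|P|$. This is linear in
$|P|$ for each fixed height and at most quadratic for all posets. For $P=Q_n$,
part~(a) gives $\lambda(Q_n)\le107n^2$, which by~(b) is sharp up to a factor
$O(\ln n)$.

Since $\Lu(2^{[N]})=N+1$, we have $R_k(P)\le k\lambda(P)$, as observed
in~\cite{AW}. Thus Theorem~\ref{thm:lubell}(a) implies the upper bound in
Theorem~\ref{thm:many}, and more generally $R_k(P)\le81khd$.

\subsection{Methods}
As in~\cite{GHM}, we cut $Q_N$ into bands of consecutive levels, and we force a
red cube to move quickly upwards through the bands and a blue cube to move
quickly downwards. We also use their random transversal conditions, which were
inspired by a construction of Talagrand~\cite{Ta}. In the coloring
of~\cite{GHM}, a set can have many independent reasons for being blue. Each must
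be destroyed separately, and this leads to the exponent $3/2$.

The new ingredient is a hierarchy of \emph{certificates}, loosely resembling a
Merkle hash tree. If a set has two substantially different certificates, then
adding a few elements merges them into one that is larger by a constant factor.
Such a set is colored red. Otherwise all its top certificates overlap heavily,
and deleting a few elements destroys them all. Such a set is colored blue. Since
certificates grow geometrically, the hierarchy has only logarithmic depth.

For the upper bound we stack intervals in which the family shatters one common
set. The stacking is that of the ``blob'' argument of~\cite{KT,AW}. We combine it
with the fact that dense families shatter random sets, used in circuit
complexity by G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{GRSS} (see
also~\cite{Ko}), and with a stopping time argument over the size of the interval.

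\section{The lower bounds}

Throughout this section $N\ge2$ and $W\ge1$ are integers, and
\begin{equation}\label{eq:par}
 t=8\ln(60N^2),\qquad s=\lceil\log_2N\rceil,\qquad
 \ell=\lfloor\log_{3/2}N\rfloor+1 .
\end{equation}
A \emph{band} is a family $\cB_a=\{S\subseteq[N]:a\le|S|<a+W\}$ with
$a\in\mathbb Z$. An \emph{up-set} is a subfamily of $2^{[N]}$ closed under taking
supersets.

\subsection{Rising and falling sets}
Let $H\colon2^{[N]}\to\mathbb Z$ be \emph{monotone}, meaning that
$H(S)\le H(S')$ whenever $S\subseteq S'$. For $u>0$, call a set $S\subseteq[N]$
\begin{itemize}
\item \emph{$u$-rising} if every $Y\subseteq[N]\setminus S$ with $|Y|\ge2W$ has a
subset $D$ with $|D|\le u$ and $H(S\cup D)>H(S)$;
\item \emph{$u$-falling} if every $Y\subseteq S$ with $|Y|\ge2W$ has a subset $D$
with $|D|\le u$ and $H(S\setminus D)<H(S)$.
\end{itemize}
The following lemma is an abstract form of the two chain arguments
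in~\cite{GHM}.

\begin{lemma}\label{lem:walk}
Let $n\ge4W$. Suppose that all members of $\cF\subseteq2^{[N]}$ are $u$-rising, or
that all are $u$-falling. If $\cF$ contains an induced copy of $Q_n$, then there
are $S,S'\in\cF$ with $H(S')-H(S)>n/(2u)$.
\end{lemma}

\begin{proof}
We first put the copy in the normal form of~\cite{AW}. Let
$\psi\colon2^{[n]}\to\cF$ be an induced embedding. For each $i\in[n]$ choose
$x_i\in\psi(\{i\})\setminus\psi([n]\setminus\{i\})$. Then $x_i\in\psi(A)$ if and
only if $i\in A$, so the $x_i$ are distinct. Identifying $i$ with $x_i$, we obtain
an $n$-set $X\subseteq[N]$ and an inclusion-preserving map $\phi\colon2^X\to\cF$
with
\[
 \phi(A)\cap X=A\qquad\text{for all }A\subseteq X.
\]

Suppose all members of $\cF$ are $u$-rising. Start with $A=\emptyset$. While
$|A|\le n/2$, the set $Y=X\setminus A$ is disjoint from $\phi(A)$ and has size at
least $2W$. Choose $D\subseteq Y$ with $|D|\le u$ and
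$H(\phi(A)\cup D)>H(\phi(A))$, and replace $A$ by $A\cup D$. Since
$\phi(A\cup D)\supseteq\phi(A)\cup D$, this increases $H(\phi(A))$ by at least one.
The process takes more than $n/(2u)$ steps.

Suppose all members are $u$-falling. Start with $A=X$. While $|A|\ge n/2$, apply
the definition to $\phi(A)$ with $Y=A$, and replace $A$ by $A\setminus D$. Since
$\phi(A\setminus D)\subseteq\phi(A)\setminus D$, this decreases $H(\phi(A))$ by at
least one. Again there are more than $n/(2u)$ steps.
\end{proof}

The main work is to construct a function with few values for which every set is
rising or falling.

\begin{proposition}\label{prop:H}
Let $M=\ell(\lfloor N/W\rfloor+1)$. There is a monotone function
$H\colon2^{[N]}\to\{0,\dots,M-1\}$ for which every $S\subseteq[N]$ is $t$-rising or
$st$-falling.
\end{proposition}

\subsection{Gates}
A \emph{gate} for a band $\cB$ is an up-set $\cG\subseteq2^{[N]}$ with the
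following property. For every $S\in\cB$ and every $Y\subseteq[N]\setminus S$ with
$|Y|\ge2W$, there is $D\subseteq Y$ with $|D|\le t$ and $S\cup D\in\cG$. Thus a gate
is easy to enter from everywhere in the band. It may nevertheless contain only a
small part of the band.

\begin{lemma}\label{lem:gate}
For every band $\cB$ there is a probability distribution on gates $\cG$ for $\cB$
such that
\[
 \PP(S\in\cG)\le\frac1{6N}\qquad\text{for every }S\in\cB .
\]
\end{lemma}

\begin{proof}
Let $\cB=\cB_a$ and $\mu=t/4$, so that $e^{\mu/2}=60N^2$. Consider the random subset
of $[N]$ that omits each element independently with probability $2^{-1/W}$. Take a
Poisson number, with mean $\mu2^{(a+W)/W}$, of independent copies of this random
set, and call them \emph{clauses}. Let $\cT$ be the up-set of all sets that meet
every clause.

The number of clauses disjoint from a fixed set $S$ is Poisson with mean
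$\mu2^{(a+W-|S|)/W}$. For $S\in\cB$ this mean lies between $\mu$ and $2\mu$. Hence
\begin{equation}\label{eq:rare}
 \PP(S\in\cT)\le e^{-\mu}=\frac1{3600N^4}\qquad(S\in\cB).
\end{equation}

Fix $S\in\cB$ and $Y\subseteq[N]\setminus S$ with $|Y|\ge2W$. Let $Z_0$ be the number
of clauses disjoint from $S\cup Y$, and let $Z_1$ be the number of clauses that are
disjoint from $S$ and meet $Y$. By Poisson splitting, $Z_0$ and $Z_1$ are
independent Poisson variables, with
\[
 \EE Z_0\le2\mu\cdot2^{-|Y|/W}\le\mu/2,\qquad \EE Z_1\le2\mu=t/2 .
\]
Using Markov's inequality for $Z_1$, we get
\begin{equation}\label{eq:open}
 \PP(Z_0=0\text{ and }Z_1\le t)\ge\frac12e^{-\mu/2}=\frac1{120N^2}.
\end{equation}
On this event, pick one element of $Y$ from each clause disjoint from $S$. This
gives $D\subseteq Y$ with $|D|\le t$ and $S\cup D\in\cT$.

Let $\cG_0$ be the union of $240N^3$ independent copies of $\cT$. There are at most
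$3^N$ pairs $(S,Y)$. By~\eqref{eq:open}, the probability that $\cG_0$ is not a gate
for $\cB$ is at most
\[
 3^N\Bigl(1-\frac1{120N^2}\Bigr)^{240N^3}\le3^Ne^{-2N}<\frac12 .
\]
By~\eqref{eq:rare}, $\PP(S\in\cG_0)\le1/(15N)$ for every $S\in\cB$. Let $\cG$ be
$\cG_0$ conditioned on being a gate. Then $\PP(S\in\cG)\le2/(15N)<1/(6N)$.
\end{proof}

Taking complements gives up-sets that cover the band and are easy to leave.

\begin{lemma}\label{lem:cover}
For every band $\cB$ there are up-sets $\cU_1,\dots,\cU_N$ such that:
\begin{enumerate}
\item[(U1)] every $S\in\cB$ belongs to some $\cU_i$;
\item[(U2)] for all $i\in[N]$, $S\in\cB$ and $Y\subseteq S$ with $|Y|\ge2W$, there is
$D\subseteq Y$ with $|D|\le t$ and $S\setminus D\notin\cU_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The family $\{[N]\setminus S:S\in\cB\}$ is a band. Take independent random gates
$\cG_1,\dots,\cG_N$ for it from Lemma~\ref{lem:gate}, and put
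$\cU_i=\{S:[N]\setminus S\notin\cG_i\}$. These are up-sets, and (U2) is the gate
property applied to $[N]\setminus S$. Property (U1) fails with probability at most
$2^N(6N)^{-N}<1$.
\end{proof}

\subsection{Certificates}
Fix a band $\cB$ and up-sets $\cU_1,\dots,\cU_N$ as in Lemma~\ref{lem:cover}.
Suppose we are given a gate $\cG_{j,I}$ for $\cB$ for each $j\in[\ell]$ and each set
of indices $I\subseteq[N]$. For every $S\subseteq[N]$ define families
$\cC_0(S),\dots,\cC_\ell(S)$ of index sets, the \emph{certificates} of $S$, by
\begin{align*}
 \cC_0(S)&=\bigl\{\{i\}:S\in\cU_i\bigr\},\\
 \cC_{j+1}(S)&=\bigl\{I\cup I':\ I,I'\in\cC_j(S),\ \ |I\cup I'|\ge(3/2)^{j+1},\ \
 S\in\cG_{j+1,\,I\cup I'}\bigr\}.
\end{align*}
We allow $I=I'$. The following properties are immediate from the definition and
induction on $j$.
\begin{enumerate}
\item[(C1)] If $S\subseteq S'$, then $\cC_j(S)\subseteq\cC_j(S')$.
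\item[(C2)] If $I\in\cC_j(S)$, then $|I|\ge(3/2)^j$, and $S\in\cU_i$ for every $i\in I$.
\item[(C3)] If $\cC_j(S)$ is empty, then so is $\cC_{j'}(S)$ for every $j'>j$.
\end{enumerate}
Because gates are rare, we can keep the number of certificates small at all
points of the band simultaneously.

\begin{lemma}\label{lem:few}
The gates $\cG_{j,I}$ can be chosen so that $|\cC_j(S)|\le N$ for all $S\in\cB$ and
$0\le j\le\ell$.
\end{lemma}

\begin{proof}
The bound is trivial for $j=0$. Suppose that the gates with first index at most
$j$ have been fixed and that the bound holds for $j$. Choose the gates
$\cG_{j+1,I}$, $I\subseteq[N]$, independently from the distribution in
Lemma~\ref{lem:gate}.

Fix $S\in\cB$. There are at most $N^2$ distinct sets of the form $I\cup I'$ with
$I,I'\in\cC_j(S)$. Each of them has its own gate, so they belong to $\cC_{j+1}(S)$
independently, each with probability at most $1/(6N)$. Therefore
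\[
 \PP\bigl(|\cC_{j+1}(S)|\ge N\bigr)\le\binom{N^2}{N}(6N)^{-N}\le(e/6)^N<2^{-N}.
\]
By a union bound, some choice of these gates works for all $S\in\cB$.
\end{proof}

Fix such gates. Let $S\in\cB$. Then $\cC_0(S)\ne\emptyset$ by (U1). Also
$\cC_\ell(S)=\emptyset$ by (C2), because $(3/2)^\ell>N$. We can thus define
\[
 \rk(S)=\max\{j:\cC_j(S)\ne\emptyset\}\in\{0,\dots,\ell-1\}.
\]
By (C1), this rank is monotone on $\cB$.

\begin{proof}[Proof of Proposition~\ref{prop:H}]
The bands $\cB_{qW}$ with $0\le q\le\lfloor N/W\rfloor$ partition $2^{[N]}$. Carry
out the construction above separately for each of them, and set
\[
 H(S)=q\ell+\rk(S)\qquad\text{for }S\in\cB_{qW}.
\]
Sets in a higher band have strictly larger values, so $H$ is monotone. Its values
lie in $\{0,\dots,M-1\}$.

Fix $S\subseteq[N]$, and let $\cB$ be its band in this partition. All gates,
up-sets $\cU_i$ and certificates below are those constructed for $\cB$. Put
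$j=\rk(S)$ and $w=(3/2)^j$.

\smallskip
\emph{Case 1: there are $I,I'\in\cC_j(S)$ with $|I\cup I'|\ge3w/2$.}
We show that $S$ is $t$-rising. Let $Y\subseteq[N]\setminus S$ with $|Y|\ge2W$. By
the gate property there is $D\subseteq Y$ with $|D|\le t$ and
$S\cup D\in\cG_{j+1,I\cup I'}$. By (C1) we have $I,I'\in\cC_j(S\cup D)$, and hence
$I\cup I'\in\cC_{j+1}(S\cup D)$. So either $S\cup D$ lies in $\cB$ and has rank greater
than $j$, or it lies in a higher band. In both cases $H(S\cup D)>H(S)$.

\smallskip
\emph{Case 2: $|I\cup I'|<3w/2$ for all $I,I'\in\cC_j(S)$.}
We show that $S$ is $st$-falling. Fix $I_0\in\cC_j(S)$. For every $I\in\cC_j(S)$,
property (C2) gives
\[
 |I_0\setminus I|=|I_0\cup I|-|I|<\frac w2\le\frac{|I_0|}2 .
\]
So $s$ independent uniformly random elements of $I_0$ all miss $I$ with probability
less than $2^{-s}\le1/N$. Since $|\cC_j(S)|\le N$, there is a set $L\subseteq I_0$ with
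$|L|\le s$ that meets every member of $\cC_j(S)$.

Let $Y\subseteq S$ with $|Y|\ge2W$. For each $i\in L$, use (U2) to choose
$D_i\subseteq Y$ with $|D_i|\le t$ and $S\setminus D_i\notin\cU_i$. Let
$D=\bigcup_{i\in L}D_i$. Then $|D|\le st$. Since the $\cU_i$ are up-sets,
$S\setminus D\notin\cU_i$ for all $i\in L$.

By (C2), a member of $\cC_j(S\setminus D)$ would be disjoint from $L$. By (C1), it
would belong to $\cC_j(S)$ and so would meet $L$. Hence
$\cC_j(S\setminus D)=\emptyset$. By (C3), either $S\setminus D$ lies in $\cB$ and has
rank less than $j$, or it lies in a lower band. In both cases
$H(S\setminus D)<H(S)$.
\end{proof}

\subsection{The colorings}

\begin{proposition}\label{prop:color}
Let $k\ge2$, $n\ge4$, $N\ge2$ and $W=\lfloor n/4\rfloor$, and let $t,s,\ell$ be as
in~\eqref{eq:par}. If
\begin{equation}\label{eq:cond}
 2st\ell\bigl(\lfloor N/W\rfloor+1\bigr)\le\lfloor k/2\rfloor\,n,
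\end{equation}
then $R_k(Q_n)>N$.
\end{proposition}

\begin{proof}
Take $H$ from Proposition~\ref{prop:H} and put $u=st$. Call a set red if it is
$u$-rising and blue otherwise. Every blue set is $u$-falling. Color $S$ by the pair
\[
 \bigl(\text{red or blue},\ \lfloor2uH(S)/n\rfloor\bigr).
\]
By~\eqref{eq:cond} we have $0\le2uH(S)/n<\lfloor k/2\rfloor$, so at most $k$ colors
are used. Within a color class the values of $H$ differ by less than $n/(2u)$. By
Lemma~\ref{lem:walk}, every color class is $Q_n$-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take $k=2$ and $N=\lfloor n^2/(4000\ln^3n)\rfloor$. As $n\to\infty$,
\[
 t\sim32\ln n,\qquad s\sim\frac{2\ln n}{\ln2},\qquad
 \ell\sim\frac{2\ln n}{\ln(3/2)},\qquad
 \lfloor N/W\rfloor+1\sim\frac n{1000\ln^3n}.
\]
The left side of~\eqref{eq:cond} is therefore $(\gamma+o(1))n$, where
$\gamma=0.256/(\ln2\cdot\ln\frac32)<0.92$. So $R(n)\ge N+1$ for large $n$.
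\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:many}]
Let $c\in(0,1)$ be sufficiently small. Coloring $Q_{k-1}$ by levels shows that
$R_k(Q_n)\ge k$, which handles $n\le3$. Let $n\ge4$ and
$N=\lfloor ckn^2/\ln^3(kn)\rfloor$. It suffices to show that $R_k(Q_n)>N$, and this
is trivial if $N<n$.

Otherwise $n\le N\le(kn)^2$. Then $st\ell\le C\ln^3(kn)$ for an absolute constant
$C$. Also $\lfloor N/W\rfloor+1\le9N/n$, because $W\ge n/8$. The left side
of~\eqref{eq:cond} is thus at most $18Cc\,kn$. For $c\le1/(54C)$ this is at most
$kn/3\le\lfloor k/2\rfloor n$, and Proposition~\ref{prop:color} applies.
\end{proof}

For a single $Q_n$-free family, gates alone suffice.

\begin{proof}[Proof of Theorem~\ref{thm:lubell}(b)]
Let $n$ be large, $N=2n^4$, $W=\lfloor n/4\rfloor$ and $b=\lfloor n/(2t)\rfloor$.
Then $bW=\Theta(n^2/\ln n)$. The bands $\cB^q=\cB_{N/2+qW}$, $q\in\mathbb Z$,
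partition $2^{[N]}$. By Lemma~\ref{lem:gate} and averaging, each $\cB^q$ has a gate
$\cG^q$ containing at most half of its members. For $S\in\cB^q$, put $H(S)=q+1$ if
$S\in\cG^q$ and $H(S)=q$ otherwise. This function is monotone. Every member of
\[
 \cF=\bigcup_{q=0}^{b-1}(\cB^q\setminus\cG^q)
\]
is $t$-rising, and $0\le H\le b-1$ on $\cF$. By Lemma~\ref{lem:walk}, $\cF$ is
$Q_n$-free. For $0\le i<bW$ we have $i\le n^2/2$, and so
\[
 \binom N{N/2+i}\Big/\binom N{N/2}=\prod_{j=1}^i\Bigl(1-\frac i{N/2+j}\Bigr)
 \ge1-\frac{i^2}{n^4}\ge\frac12 .
\]
Hence $|\cF|\ge\frac14bW\binom N{N/2}$, as required.
\end{proof}

\section{The upper bound}

A family $\cE$ \emph{shatters} a set $X$ if $\{E\cap X:E\in\cE\}=2^X$. Subsets of
shattered sets are shattered. We use two classical results.
\begin{itemize}
\item \emph{Pajor's lemma}~\cite{Pa}. A family $\cE$ of subsets of a finite set
shatters at least $|\cE|$ sets.
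\item \emph{The Kruskal--Katona theorem in Lov\'asz's
form}~\cite[Problem~13.31(b)]{Lo}. Let $1\le d\le i\le x$, with $x$ real. The members
of a family of $\binom xi$ sets of size $i$ contain at least $\binom xd$ distinct
sets of size $d$.
\end{itemize}
The next lemma is a version, for the middle level, of the shattering lemma
of~\cite{GRSS}.

\begin{lemma}\label{lem:shatter}
Let $1\le d\le r$, let $|Z|=2r$ and let $\cE\subseteq2^Z$. If $\cE$ shatters at most
half of the $d$-subsets of $Z$, then $\cE$ contains at most a fraction $2e^{-r/(4d)}$
of the $r$-subsets of $Z$.
\end{lemma}

\begin{proof}
Let $\pi_i$ be the fraction of $i$-subsets of $Z$ shattered by $\cE$. Suppose that
$i\ge d$ and $\pi_i>0$, and write $\pi_i\binom{2r}i=\binom xi$ with $i\le x\le2r$. The
ratios $(x-j)/(2r-j)$, $0\le j<i$, are positive and nonincreasing in $j$. By the
Kruskal--Katona theorem,
\[
 \pi_i=\prod_{j=0}^{i-1}\frac{x-j}{2r-j}
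 \le\Bigl(\prod_{j=0}^{d-1}\frac{x-j}{2r-j}\Bigr)^{i/d}\le\pi_d^{i/d}.
\]
(This inequality is due to Bollob\'as and Thomason~\cite{BT}.) As $\pi_d\le1/2$, it
follows that $\pi_i\le2\cdot2^{-i/d}$ for all $i$, the case $i<d$ being trivial.

List $Z$ in a uniformly random order as $z_1,z_1',\dots,z_r,z_r'$. For
$A\subseteq[r]$, the set
\[
 T(A)=\{z_i:i\in A\}\cup\{z_i':i\notin A\}
\]
is a uniformly random $r$-subset of $Z$. Put $\cE'=\{A\subseteq[r]:T(A)\in\cE\}$. If
$\cE'$ shatters $I\subseteq[r]$, then $\cE$ shatters $\{z_i:i\in I\}$, and the latter
event has probability $\pi_{|I|}$. By Pajor's lemma, the fraction of $r$-subsets of
$Z$ that lie in $\cE$ is
\[
 \frac{\EE|\cE'|}{2^r}\le2^{-r}\sum_{i=0}^r\binom ri\pi_i
 \le2\Bigl(\frac{1+2^{-1/d}}2\Bigr)^r\le2\Bigl(1-\frac1{4d}\Bigr)^r\le2e^{-r/(4d)}.
\]
Here we used $2^{-y}\le1-y/2$ for $0\le y\le1$.
\end{proof}

For the rest of the section, fix $P$, $h$ and $d$ as in
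Theorem~\ref{thm:lubell}(a), and a $P$-free family $\cF\subseteq2^{[N]}$. For
integers $0\le r\le m\le N-r$, an \emph{$(m,r)$-interval} is a family
\[
 [A,B]=\{S:A\subseteq S\subseteq B\},\qquad A\subseteq B\subseteq[N],\quad
 |A|=m-r,\quad|B|=m+r .
\]
It is isomorphic to $2^{B\setminus A}$, and its middle level consists of its
$m$-sets. For $r\ge d$, let $\pi([A,B])$ be the fraction of $d$-subsets of
$B\setminus A$ that are shattered by $\cF\cap[A,B]$. Let $p(m,r)$ be the average of
$\pi$ over all $(m,r)$-intervals.

\begin{lemma}\label{lem:stack}
For every $r\ge d$ we have $\sum_{m=r}^{N-r}p(m,r)\le2r(h-1)$.
\end{lemma}

\begin{proof}
We may assume that $N\ge2r$. Choose a uniformly random $d$-set $X\subseteq[N]$ and a
uniformly random ordering of $[N]\setminus X$. Let $Y_i$ be the set of the first $i$
elements in this ordering. For $r\le m\le N-r$ put
\[
 V_m=[\,Y_{m-r},\ Y_{m+r-d}\cup X\,].
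\]
By symmetry, $V_m$ is a uniformly random $(m,r)$-interval, and given $V_m=[A,B]$, the
set $X$ is a uniformly random $d$-subset of $B\setminus A$. Call $m$ \emph{good} if
$\cF\cap V_m$ shatters $X$. Then $m$ is good with probability $p(m,r)$. It suffices
to show that there are never more than $2r(h-1)$ good values.

If there are more, then there are good values $m_1<\dots<m_h$ that are congruent
modulo $2r$. Fix an induced embedding $\iota\colon P\to2^X$. For $u\in P$, let
$g(u)\in[h]$ be the size of a largest chain with top element $u$. Since $m_{g(u)}$ is
good, we can choose
\[
 \phi(u)\in\cF\cap V_{m_{g(u)}}\qquad\text{with}\qquad\phi(u)\cap X=\iota(u).
\]
If $u<v$, then $\iota(u)\subseteq\iota(v)$ and $m_{g(u)}+2r\le m_{g(v)}$. Hence
\[
 \phi(u)\subseteq Y_{m_{g(u)}+r-d}\cup\iota(u)\subseteq Y_{m_{g(v)}-r}\cup\iota(v)
 \subseteq\phi(v).
\]
Conversely, $\phi(u)\subseteq\phi(v)$ implies $\iota(u)\subseteq\iota(v)$, and so
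$u\le v$. Thus $\cF$ contains an induced copy of $P$, a contradiction.
\end{proof}

Using Lemmas~\ref{lem:shatter} and~\ref{lem:stack} with a single value of $r$ would
leave an error term that grows with $N$. We remove it by using many scales at once.

\begin{lemma}\label{lem:scales}
Let $0\le m\le N$, let $f_m$ be the fraction of $m$-subsets of $[N]$ that belong to
$\cF$, and let $J=J(m)=\lfloor\min(m,N-m)/(4d)\rfloor$. Then
\[
 f_m\le2e^{-J}+4\sum_{j=1}^Je^{1-j}\,p(m,4dj).
\]
\end{lemma}

\begin{proof}
Choose random intervals $K_J\supseteq K_{J-1}\supseteq\dots\supseteq K_0$ as follows.
Let $K_J$ be a uniformly random $(m,4dJ)$-interval. Given $K_J,\dots,K_{j+1}$, let
$K_j$ be a uniformly random $(m,4dj)$-interval contained in $K_{j+1}$. By symmetry,
each $K_j$ is uniformly distributed among all $(m,4dj)$-intervals. The last interval
$K_0$ consists of a single $m$-set $S$. Given $K_J,\dots,K_j$, this set is uniformly
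distributed in the middle level of $K_j$. In particular $\PP(S\in\cF)=f_m$.

Let $\tau$ be the largest $j\in\{1,\dots,J\}$ with $\pi(K_j)\le1/2$, and let $\tau=0$
if there is none. The event $\{\tau=j\}$ is determined by $K_J,\dots,K_j$. For
$j\ge1$, condition on these intervals and apply Lemma~\ref{lem:shatter} to
$\cF\cap K_j$ with $r=4dj$. This gives
\[
 \PP(S\in\cF\text{ and }\tau=j)\le2e^{-j}\,\PP(\tau=j).
\]
The same inequality is trivial for $j=0$. If $\tau=j<J$, then $\pi(K_{j+1})>1/2$. By
Markov's inequality, $\PP(\tau=j)\le2p(m,4d(j+1))$ for all $j<J$. Summing over
$0\le j\le J$, and using $\PP(\tau=J)\le1$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lubell}(a)]
We have $\Lu(\cF)=\sum_{m=0}^Nf_m$. Each nonnegative integer equals $J(m)$ for at
most $8d$ values of $m$. Moreover, $j\le J(m)$ if and only if $4dj\le m\le N-4dj$.
Summing Lemma~\ref{lem:scales} over $m$ and applying Lemma~\ref{lem:stack} with
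$r=4dj$, we obtain
\begin{align*}
 \Lu(\cF)&\le16d\sum_{j\ge0}e^{-j}+4\sum_{j\ge1}e^{1-j}\cdot8dj(h-1)\\
 &=\frac{16d}{1-e^{-1}}+\frac{32d(h-1)}{(1-e^{-1})^2}\le26d+81d(h-1).\qedhere
\end{align*}
\end{proof}

Taking $P=Q_n$, $d=n$ and $h=n+1$ gives $R_k(Q_n)\le k(81n^2+26n)\le107kn^2$. This
completes the proof of Theorem~\ref{thm:many}.

\end{document}
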